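\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\inv{^{-1}}
\newcommand\E{\mathbb E}
\newcommand\Ra{\mathbb R}
\newcommand\Za{\mathbb Z}
\newcommand\cP{\mathcal P}
\newcommand\cI{\mathcal I}
\newcommand\cM{\mathcal M}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gap}{gap}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[$\Aut(F_n)$, stiffness and equidistribution]{$\Aut(F_n)$, stiffness
and equidistribution in compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
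Suppose $a_1,\ldots,a_n$ generate a dense subgroup of a compact
connected Lie group $K$, and repeatedly multiply a random entry by
another random entry or its inverse. This is the standard random walk
of $\Aut(F_n)$ on $\Hom(F_n,K)$. Ergodicity of the action, which gives
Fisher's zero-one law for the spectral gap, describes the walk only
for almost every starting point.

We prove that if $n$ is large in terms of $\dim K$, then the walk
converges to Haar measure from \emph{every} such starting point, and
all of its stationary measures are invariant. The proof rests on a
general theorem, valid in every dimension and with no assumption on
Lyapunov exponents: a stationary measure for random $C^1$
diffeomorphisms of a closed manifold is invariant unless some
invariant measurable field of tangent subspaces has its volume
contracted on average.
\end{abstract}

\maketitle

\section{Introduction.}
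\label{section:results}

Let $K$ be a compact Lie group. Call $a=(a_1,\ldots,a_n)$ in
$K^n=\Hom(F_n,K)$ {\em dense} if its entries generate a dense subgroup
of $K$. A {\em move} replaces one entry $a_i$ by $a_j^{\pm1}a_i$ or
$a_ia_j^{\pm1}$, where $j\neq i$. The $4n(n-1)$ moves generate a
subgroup of index two in $\Aut(F_n)$. Let $\mu_n$ be the uniform
measure on them, and let $a(k)$ be the result of applying $k$
independent random moves to $a$. This is the {\em product replacement
walk}, introduced for finite groups in \cite{CLMNO}.

Gamburd, Jakobson and Sarnak conjectured that almost every tuple in
$SU(2)^n$ has a spectral gap on $L^2(SU(2))$ \cite{GJS}. Fisher showed,
using the ergodicity of $\Out(F_n)$, that for $n\geq3$ the tuples with
a gap form a null or a conull set, and he suggested that the
symmetries of $F_n$ could play a part in proving the conjecture
\cite{Fi}. The case $n=2$ of this zero-one law is in \cite{PS}. The
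tuples known to have a gap, such as the dense algebraic ones
\cite{BG}, form a null set, so ergodicity says nothing about where the
walk takes them. Our first theorem determines this for every dense
tuple.

\begin{theorem}
\label{theorem:equidistribution} Let $K$ be a compact connected Lie
group. There is an $n_0$, depending only on $\dim K$, such that for
$n\geq n_0$ and every dense $a\in K^n$:
\begin{enumerate}
\item the law of $a(k)$ converges weakly to Haar measure on $K^n$,
uniformly for $a$ in any compact set of dense tuples;
\item almost surely, the sequence $a(1),a(2),\ldots$ is
equidistributed in $K^n$.
\end{enumerate}
\end{theorem}

\noindent No algebraic or Diophantine condition is placed on $a$. We
do not prove the spectral gap conjecture, and Theorem
\ref{theorem:equidistribution} carries no rate. It does reduce the
conjecture, for large $n$, to a statement about the generating sets of
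any one dense subgroup; see Corollary \ref{corollary:gap}.

The difficulty is to show that stationary measures are invariant, the
property Furstenberg called {\em stiffness} \cite{Fu}. We obtain it
from a theorem about arbitrary random diffeomorphisms. Let $M$ be a
closed manifold and $\mu$ a compactly supported probability measure on
$\Diff^1(M)$. A probability measure $\nu$ on $M$ is {\em stationary} if
$\int g_*\nu\,d\mu(g)=\nu$, and {\em invariant} if $g_*\nu=\nu$ for
almost every $g$. The {\em Furstenberg entropy} $h(\nu)$ of a
stationary measure is the mutual information between $g$ and $gX$,
where $g$ and $X$ are independent with laws $\mu$ and $\nu$. It
vanishes exactly when $\nu$ is invariant. An {\em invariant field} is a
measurable choice of subspaces $V(x)\subset T_xM$ with
$D_xg\,V(x)=V(gx)$ for $\mu\times\nu$-almost every $(g,x)$. Its average
rate of volume growth is
$$\chi(V)=\iint\log\Jac(D_xg|V(x))\,d\mu(g)\,d\nu(x).$$

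\begin{theorem}
\label{theorem:general} For every stationary measure $\nu$ there is an
invariant field $V$ with
$$h(\nu)\leq-\chi(V).$$
In particular, $\nu$ is invariant unless some invariant field has
$\chi(V)<0$.
\end{theorem}

The classical invariance principle says that a stationary measure with
no negative Lyapunov exponent is invariant \cite{Le,Ba,AV}. Theorem
\ref{theorem:general} says that contraction matters only along
subspaces which do not depend on the future of the walk. Stiffness in
the presence of negative exponents was proved for tori and homogeneous
spaces by Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and by
Benoist and Quint \cite{BQ}, and for surfaces by Brown and Rodriguez
Hertz \cite{BR}. For diffeomorphisms in higher dimension there are
results under further hypotheses of expansion and on the Lyapunov
spectrum \cite{BEFR,BZ}. These works use exponential drift or
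sum-product estimates, and they obtain more than invariance. Our proof
uses neither tool and gives only invariance, which for $\Aut(F_n)$ is
all we need.

On $\Hom(F_n,K)$, ergodicity for $n\geq3$ is due to Goldman \cite{Go}
and Gelander \cite{Ge}. Cantat, Dupont and Martin-Baillon classified
orbit closures and invariant measures for large $n$ \cite{CDM2}; see
also Avni and Gelander \cite{AG}. Stationary measures have been studied
for $n=2$ and $K=SU(2)$, where the dynamics takes place on surfaces
\cite{Ch,CDM1}. We know of no earlier classification of stationary
measures, and no equidistribution theorem for every dense starting
point, when $n\geq3$ and $K$ is connected and nonabelian.

The idea behind Theorem \ref{theorem:general} is as follows. By
stationarity, $h(\nu)$ is the entropy that $\nu$ loses at a small
scale when balls are replaced by their preimages under $g$, which are
ellipsoids. After averaging over scales, the entropy of any measure is
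almost a convex function of the logarithm of the ellipsoid. So nothing
is lost if the random ellipsoids are balanced around a ball. The metric
can be chosen to balance them, to any accuracy, unless there is a
contracted invariant field.

Several ingredients have precedents. That ellipsoids in general
position lose no entropy is the theme of the subcritical estimates of
B\'enard and He \cite{BH}. The passage from submodularity to convexity
is familiar from discrete convex analysis \cite{Mu}. The choice of
metric follows the finiteness criterion for Brascamp--Lieb inequalities
\cite{BCCT}, and the field $V$ is analogous to the filtration of
Furstenberg and Kifer \cite{FK}. In \S\ref{section:furtherresults} we
state some further results and the tools we quote. All proofs are in
\S\ref{section:proofs}.

\section{Further results and stationary measures on representation
varieties.} \label{section:furtherresults}

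Stiffness holds on all of $K^n$, and $K$ need not be connected.

\begin{theorem}
\label{theorem:stiff} Let $K$ be any compact Lie group. If $n$ is
large enough in terms of $\dim K$, then every $\mu_n$-stationary
probability measure on $K^n$ is invariant under all moves.
\end{theorem}

\noindent This reduces the classification of stationary measures to
that of invariant measures, treated in \cite{CDM2,AG}. We do not use
those results, and prove the one case we need in Lemma
\ref{lemma:haar}.

For $a\in SU(2)^n$, let $\gap(a)$ be the infimum of
$\max_i\|a_iv-v\|$ over unit vectors $v\in L^2(SU(2))$ of mean zero.

\begin{corollary}
\label{corollary:gap} Let $K=SU(2)$ and $n\geq n_0$. Suppose there are
one dense tuple $a$ and one $\varepsilon>0$ such that the probability
of $\gap(a(k))\geq\varepsilon$ does not tend to zero. Then almost every
tuple in $SU(2)^n$ has a spectral gap.
\end{corollary}

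Theorem \ref{theorem:general} also has the following immediate
consequences, which do not involve $\Aut(F_n)$.

\begin{corollary}
\label{corollary:general} A stationary measure $\nu$ is invariant in
each of the following cases.
\begin{enumerate}
\item Almost every $g$ preserves a fixed smooth volume, and the only
invariant fields are $0$ and $TM$.
\item For some $k\geq1$ we have
$\int\log\Jac(D_xg|V)\,d\mu^{*k}(g)\geq0$ for all $x\in M$ and all
subspaces $V\subset T_xM$.
\end{enumerate}
\end{corollary}

We will use the following result of Guo, Shamai and Verd\'u
\cite{GSV}. Here and below, $I$ is mutual information and $H$ is
Shannon entropy.

\begin{theorem}[Guo--Shamai--Verd\'u]
\label{theorem:gsv} Let $\xi$ be a bounded real random variable, $Z$ an
independent standard Gaussian, and $Y=e^u\xi+Z$. Then
$$\frac{d}{du}I(\xi;Y)=e^{2u}\,\E\big(\xi-\E[\xi|Y]\big)^2.$$
\end{theorem}

We also use the multiplicative ergodic theorem \cite{Ru}, and two
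standard facts about random walks. The first is Foguel's theorem
\cite{Fo}: if two consecutive convolution powers of a probability
measure $\mu$ on a countable group are not mutually singular, then
$\mu^{*(k+1)}-\mu^{*k}$ tends to zero in total variation. Its use to
remove Ces\`aro averages is taken from \cite{Be}. The second is
Breiman's law of large numbers \cite{Br}: for a random walk by
homeomorphisms of a compact metric space, with any starting point,
almost surely every limit of the empirical measures is stationary.

\section{Proofs of the main results.} \label{section:proofs}

The first three lemmas lead to Theorem \ref{theorem:general}. The next
four rule out contracted fields on $K^n$, and the last two identify the
limit of the walk. We write $\|A\|$ for the Hilbert--Schmidt norm and
identify scalars with multiples of the identity. For symmetric $A$,
let $\tr_-A$ be the sum of the absolute values of its negative
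eigenvalues. Then $-\tr(CA)\leq\tr_-A$ whenever $0\leq C\leq1$.

\begin{lemma}
\label{lemma:convex} Let $\xi$ be a bounded random vector in $\Ra^D$
and $Z$ an independent standard Gaussian vector. For symmetric $A$ put
$\cI(A)=I(\xi;e^A\xi+Z)$. For each $S>0$ there is a symmetric matrix
$C$ with $0\leq C\leq1$ such that, for all symmetric $A$,
$$\frac1S\int_S^{2S}\big(\cI(s+A)-\cI(s)\big)\,ds\ \geq\
\tr(CA)-\frac{\|A\|^2}{2S}.$$
\end{lemma}

\begin{proof}
Put
$$C=\frac1S\int_S^{2S}e^{2s}\,\E\Cov(\xi\,|\,e^s\xi+Z)\,ds.$$
The estimate $e^{-s}(e^s\xi+Z)$ of $\xi$ has error covariance
$e^{-2s}$, and the conditional mean does at least as well. So
$0\leq C\leq1$.

Take an orthonormal basis in which $A$ is diagonal, with entries
$\alpha=(\alpha_i)$. For $u\in\Ra^D$ let $Y_i=e^{u_i}\xi_i+Z_i$ and
$f(u)=I(\xi;Y)$, a smooth function of $u$. Theorem \ref{theorem:gsv},
applied conditionally on the $Y_j$ with $j\neq i$, gives
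$$\partial_if(u)=e^{2u_i}\,\E\big(\xi_i-\E[\xi_i|Y]\big)^2\in[0,1].$$
Lowering $u_j$ amounts to adding independent noise to $Y_j$ and
rescaling, which cannot improve the estimate of $\xi_i$. Hence
$\partial_i\partial_jf\leq0$ for $i\neq j$.

Let $\mathbf 1=(1,\ldots,1)$ and
$\bar f(u)=\frac1S\int_S^{2S}f(u+s\mathbf 1)\,ds$. The Hessian
$(\bar f_{ij})$ has nonpositive entries off the diagonal, and its row
sums are
$$\sum_j\bar f_{ij}(u)=\frac{\partial_if(u+2S\mathbf 1)-
\partial_if(u+S\mathbf 1)}{S}\geq-\frac1S.$$
Therefore, at every point,
$$\sum_{i,j}\bar f_{ij}\alpha_i\alpha_j=
\sum_i\alpha_i^2\sum_j\bar f_{ij}-
\sum_{i<j}\bar f_{ij}(\alpha_i-\alpha_j)^2\geq-\frac{\|A\|^2}{S}.$$
Since $\partial_i\bar f(0)=C_{ii}$, the lemma is Taylor's formula for
$\bar f(\alpha)-\bar f(0)$.
\end{proof}

Now let $M,\mu,\nu$ be as in Theorem \ref{theorem:general}. Given a
smooth Riemannian metric, put
$A_g(x)=\frac12\log\big((D_xg)^*D_xg\big)$, a symmetric operator on
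$T_xM$.

\begin{lemma}
\label{lemma:entropy} There is a constant $c_0$, depending only on $M$
and the metric, such that for all $k$,
$$k\,h(\nu)\leq\int\tr_-\Big(\int A_g(x)\,d\mu^{*k}(g)\Big)\,d\nu(x)+c_0.$$
\end{lemma}

\begin{proof}
In this proof $O(1)$ is bounded in terms of $M$ and the metric alone.
Let $X$ have law $\nu$, let $g_1,g_2,\ldots$ be independent of law
$\mu$ and independent of $X$, and put $X_k=g_k\cdots g_1X$. Since $g_k$
is a bijection independent of $(g_1,\ldots,g_{k-1},X)$, the chain rule
gives
$$I(g_1,\ldots,g_k;X_k)=h(\nu)+I(g_1,\ldots,g_{k-1};X_{k-1}).$$
So $I(g;gX)=k\,h(\nu)$ when $g$ has law $\mu^{*k}$.

For small $r$ let $\cP_r$ be a Voronoi partition of $M$ for a maximal
$r/2$-separated set. Its cells have diameter at most $r$, and a set of
diameter $O(r)$ meets $O(1)$ cells. Let $I_r=I(g;\cP_r(gX))$. By lower
semicontinuity of mutual information,
$\liminf_{r\to0}I_r\geq k\,h(\nu)$. By stationarity,
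\begin{equation}
\label{equation:Ir} I_r=H(\cP_r(X))-\int H(\cP_r(gX))\,d\mu^{*k}(g),
\end{equation}
where $g$ is fixed inside the integral.

Let $\mathcal G$ be the support of $\mu^{*k}$ together with the
identity, a compact set. Choose $S$ so large that $e^S$ is a Lipschitz
constant for every $g\inv$ with $g\in\mathcal G$. Let $\rho$ be small,
and let $r=\rho e^{-s}$ with $S\leq s\leq2S$. For each cell
$c\in\cP_\rho$ pick $x_c\in c$ and use the coordinate
$\xi(x)=\rho\inv\exp_{x_c}\inv(x)$ on $c$. Let $\cI_c$ be the function
of Lemma \ref{lemma:convex} for $\xi(X)$ conditioned on $X\in c$.

Fix $g\in\mathcal G$. For $x,x'\in c$ we have
$$d(gx,gx')=\rho\,\big|D_{x_c}g\,(\xi(x)-\xi(x'))\big|+o(\rho)$$
as $\rho\to0$, uniformly in $g,c,x,x'$. So once $\rho$ is small in
terms of $k$ and $S$,
$$\Big|\,r\inv d(gx,gx')-
\big|e^{s+A_g(x_c)}(\xi(x)-\xi(x'))\big|\,\Big|\leq1.$$
Partition $c$ once by $\cP_r(gx)$, and once by the unit cube containing
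$e^{s+A_g(x_c)}\xi(x)$. Each cell of either partition meets $O(1)$
cells of the other, so their entropies differ by $O(1)$.

For any bounded random vector $W$, with coordinatewise integer part
$\lfloor W\rfloor$, we have
$$I(W;W+Z)=H(\lfloor W\rfloor)-H(\lfloor W\rfloor\,|\,W+Z)
+I(W;W+Z\,|\,\lfloor W\rfloor).$$
The last two terms are $O(1)$, because
$\lfloor W\rfloor-\lfloor W+Z\rfloor$ and $W-\lfloor W\rfloor$ have
second moments $O(1)$. Also $H(\cP_\rho(X)\,|\,\cP_r(gX))=O(1)$, by the
choice of $S$. Putting these together,
$$H(\cP_r(gX))=H(\cP_\rho(X))+\sum_c\nu(c)\,\cI_c(s+A_g(x_c))+O(1).$$
Insert this in \eqref{equation:Ir}, using it also for the identity.
For every $s\in[S,2S]$ we get
$$\inf_{r\leq\rho}I_r\leq\sum_c\nu(c)\int
\big(\cI_c(s)-\cI_c(s+A_g(x_c))\big)\,d\mu^{*k}(g)+O(1).$$
Average over $s$ and apply Lemma \ref{lemma:convex} in each cell. The
matrix $C$ depends on the cell but not on $g$. So
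$$\inf_{r\leq\rho}I_r\leq\sum_c\nu(c)\tr_-\Big(\int A_g(x_c)\,
d\mu^{*k}(g)\Big)+\frac{\sup_{g,x}\|A_g(x)\|^2}{2S}+O(1).$$
Now let $\rho\to0$, using the continuity of $A_g$, and then
$S\to\infty$.
\end{proof}

We next let $k$ tend to infinity. For $\nu$-almost every $x$ and almost
every sequence $(g_i)$, let $E_\tau\subset T_xM$ be the subspace of
vectors whose exponential growth rate under $D_x(g_k\cdots g_1)$ is at
most $\tau$. It does not depend on the metric. Fix $R$ larger than the
absolute values of all Lyapunov exponents. For an inner product $Q$ on
$T_xM$, let $P^Q_E$ be the orthogonal projection onto a subspace $E$.
Taking expectations over $(g_i)$, define
\begin{align*}
\bar A(x,Q)&=R-\E\int_{-R}^RP^Q_{E_\tau}\,d\tau,\\
\Lambda(x,V)&=R\dim V-\E\int_{-R}^R\dim(V\cap E_\tau)\,d\tau.
\end{align*}
By the multiplicative ergodic theorem and bounded convergence, for
almost every $x$,
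\begin{equation}
\label{equation:met}
\begin{aligned}
\frac1k\int A_g(x)\,d\mu^{*k}(g)&\longrightarrow\bar A(x,Q),\\
\frac1k\int\log\Jac(D_xg|V)\,d\mu^{*k}(g)&\longrightarrow\Lambda(x,V)
\quad\text{for all }V\subset T_xM,
\end{aligned}
\end{equation}
where $Q$ is the value at $x$ of the metric defining $A_g$. The
function $\Lambda(x,\cdot)$ is lower semicontinuous on each
Grassmannian, so it has a minimum $\lambda(x)$ over all subspaces.
Taking $V=0$ shows that $\lambda(x)\leq0$.

\begin{lemma}
\label{lemma:metric} For every $\kappa>-\lambda(x)$ there is an inner
product $Q$ on $T_xM$ with $\tr_-\bar A(x,Q)\leq\kappa$.
\end{lemma}

\begin{proof}
Use a reference inner product to regard $Q$ as a positive operator.
Let $\det(Q|E)$ be the determinant of the restriction of the form $Q$
to $E$, in a reference orthonormal basis of $E$. Put
$$F(Q)=\E\int_{-R}^R\log\det(Q|E_\tau)\,d\tau-R\log\det Q+\tr Q+
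\kappa\log\tr Q\inv.$$
For symmetric $N\neq0$ the function $t\mapsto F(e^{tN})$ is convex,
since by the Cauchy--Binet formula $\det(e^{tN}|E)$ is a positive
combination of exponentials in $t$. We claim that it tends to $+\infty$
with $t$.

If $N$ has a positive eigenvalue, then $\tr e^{tN}$ grows exponentially
and the other terms are $O(t)$. Otherwise let $-b<0$ be the least
eigenvalue, and let $V_s$ be the sum of the eigenspaces with eigenvalue
less than $-s$. Taking a basis of $E$ adapted to the $V_s$, we see that
$$t\inv\log\det(e^{tN}|E)\longrightarrow-\int_0^b\dim(E\cap V_s)\,ds.$$
Hence $t\inv F(e^{tN})$ tends to
$\int_0^b\Lambda(x,V_s)\,ds+\kappa b\geq(\lambda(x)+\kappa)b>0$, which
proves the claim.

The set of $N$ with $F(e^N)\leq F(1)$ is closed and star-shaped and
contains no ray, so it is compact. Thus $F$ attains its minimum at some
$Q$. If $N$ is self-adjoint for $Q$, the derivative of
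$\log\det(Q(1+tN)|E)$ at $t=0$ is $\tr(P_E^QN)$. So the vanishing of
the derivative of $F$ says that
$$\bar A(x,Q)=Q-\kappa\,\frac{Q\inv}{\tr Q\inv}.$$
The negative eigenvalues of this operator sum to at least $-\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:general}]
Lemma \ref{lemma:entropy} and \eqref{equation:met} give
$$h(\nu)\leq\int\tr_-\bar A(x,Q_x)\,d\nu(x)$$
for every smooth metric $Q$. The integrand is at most $R\dim M$ and is
continuous in $Q_x$. Every measurable metric is an almost everywhere
limit of smooth ones, so the inequality holds for measurable metrics as
well. Fix $\varepsilon>0$ and a sequence of smooth metrics whose values
are dense at each point. At $x$, use the first one for which
$\tr_-\bar A(x,Q_x)<-\lambda(x)+\varepsilon$; it exists by Lemma
\ref{lemma:metric}. Letting $\varepsilon\to0$ gives
$h(\nu)\leq-\int\lambda\,d\nu$.

It remains to find $V$. For any subspaces $V,W,E$ we have
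$$\dim((V+W)\cap E)+\dim(V\cap W\cap E)\geq\dim(V\cap E)+\dim(W\cap E).$$
Hence
$\Lambda(x,V+W)+\Lambda(x,V\cap W)\leq\Lambda(x,V)+\Lambda(x,W)$, and a
sum of minimizers of $\Lambda(x,\cdot)$ is a minimizer. Let $V(x)$ be
the largest minimizer. By the measurable selection theorem, $\lambda$
and $V$ are $\nu$-measurable. Conditioning on $g_1$ gives
$$\lambda(x)=\int\Lambda(gx,D_xg\,V(x))\,d\mu(g)\geq
\int\lambda(gx)\,d\mu(g).$$
The two ends have the same integral, by stationarity. So for almost
every $(g,x)$ the space $D_xg\,V(x)$ is a minimizer at $gx$, and thus
lies in $V(gx)$. Since $\dim V(x)$ and $\dim V(gx)$ have the same
integral, $V$ is an invariant field. Finally, by the chain rule and
stationarity, the integral over $x$ of
$\frac1k\int\log\Jac(D_xg|V(x))\,d\mu^{*k}(g)$ is $\chi(V)$ for every
$k$. So $\int\lambda\,d\nu=\chi(V)$ by \eqref{equation:met}.
\end{proof}

The definition of $\chi$ makes sense in any measurable Euclidean bundle
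to which the maps $g$ lift linearly, provided the lifts and their
inverses are uniformly bounded. The next lemma, for such bundles, is
standard.

\begin{lemma}
\label{lemma:additive} Let $\nu$ be stationary.
\begin{enumerate}
\item If $u$ is a real measurable function and $u(gx)-u(x)$ is bounded,
then $u(gx)-u(x)$ has mean zero for $\mu\times\nu$.
\item If $p$ is an equivariant measurable bundle map and $V$ is an
invariant field, then $\chi(V)=\chi(V\cap\ker p)+\chi(pV)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is clear for bounded $u$, and follows in general by
truncation and dominated convergence. For the second, let $\theta(x)$
be the Jacobian of the isomorphism $V/(V\cap\ker p)\to pV$ at $x$. The
logarithmic Jacobian on $V$, minus those on $V\cap\ker p$ and on $pV$,
is bounded and equals $\log\theta(x)-\log\theta(gx)$.
\end{proof}

We now turn to $K^n$. Indices $i,j$ will run over
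$\{\pm1,\ldots,\pm n\}$, with $a_{-i}=a_i\inv$. For $|i|\neq|j|$, let
$\phi_{ij}$ replace $a_i$ by $a_j\inv a_i$. These are exactly the
moves, and $\sum'$ denotes a sum over such pairs $(i,j)$.

Let $U$ be a real orthogonal representation of $K$ of dimension $d$,
and write $a_i$ also for its action on $U$. {\em In the next three
lemmas, implied constants depend only on $d$.} For $i>0$ let
$\iota_i:U\to U^n$ be the $i$th coordinate inclusion, and put
$\iota_{-i}=-\iota_ia_i$. For $X\in U^n$ write $X_i=\iota_i^*X$. Lift
$\phi_{ij}$ to the linear map $T_{ij}$ of $U^n$ which replaces $X_i$ by
$a_j\inv(X_i-X_j)$ and keeps the other $n-1$ coordinates. When $U$ is
the Lie algebra of $K$ and $X_i=\dot a_ia_i\inv$, this is the
derivative of $\phi_{ij}$. In all cases $T_{ij}$ is the shear
$1-\iota_i\iota_j^*$ followed by an isometry. So its logarithmic
Jacobian on any subspace is $O(1)$. Put
$$m=\frac1{2n}\sum_ia_i,\qquad \delta=\sum_i\iota_i,\qquad B=\delta(U).$$
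Then $m$ is symmetric, $(\delta Y)_i=(1-a_i)Y$, and
$\delta^*\delta=2n(1-m)$. Moreover $T_{ij}$ carries $\delta Y$ at $a$
to $\delta Y$ at $\phi_{ij}a$, so $B$ is an invariant field.

Let $V\subset U^n$ be a subspace of dimension $v$ and codimension $w$,
with orthogonal projection $P$. Put
$$G_{ij}=\iota_i^*P\iota_j,\qquad\bar G=\frac1{2n}\sum_iG_{ii},\qquad
J(V)={\sum}'\,2\log\Jac(T_{ij}|V).$$
Note that $0\leq G_{ii}\leq1$, that $G_{-i,-i}=a_i\inv G_{ii}a_i$, and
that $\sum_{i>0}\tr G_{ii}=v$.

\begin{lemma}
\label{lemma:jacobian} For every $a$ and $V$,
\begin{equation}
\label{equation:large} J(V)\geq2n^2\tr(\bar G-\bar G^2)-O(w).
\end{equation}
If $V$ contains $B$, then
\begin{equation}
\label{equation:small} J(V)=4(n-1)\sum_{i>0}\log\det(1+G_{ii})
-4n\tr(1-m)+O(v\sqrt n+v^2).
\end{equation}
\end{lemma}

\begin{proof}
Fix $i,j$ and put $p=G_{ii}$, $q=G_{jj}$, $b=G_{ij}$. We have
$|T_{ij}X|^2=|X|^2-2\langle X_i,X_j\rangle+|X_j|^2$. The identity
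$\det(1+\alpha\beta)=\det(1+\beta\alpha)$ and one row operation give
$$\Jac(T_{ij}|V)^2=\det\left(1+
\begin{pmatrix}0&-1\\-1&1\end{pmatrix}
\begin{pmatrix}p&b\\b^*&q\end{pmatrix}\right)
=\det\begin{pmatrix}1-b^*&-q\\1-p&1-b\end{pmatrix}.$$
If $\|b\|\leq\frac12$, this equals
$\det(1-b)^2\det(1+\tilde Y\tilde Y^*)$ with
$\tilde Y=q^{1/2}(1-b)\inv(1-p)^{1/2}$. Put
$Y_{ij}=q^{1/2}(1-p)^{1/2}$, so that $\tilde Y=Y_{ij}+O(\|b\|)$. The
gradient of $Y\mapsto\log\det(1+YY^*)$ is $O(\|Y\|)$. Therefore
$$2\log\Jac(T_{ij}|V)=\log\det(1+Y_{ij}Y_{ij}^*)-2\tr b+
O\big(\|b\|\,\|Y_{ij}\|+\|b\|^2\big).$$
This also holds when $\|b\|>\frac12$, as every term is then $O(1)$.

The off-diagonal blocks of $P$ and $1-P$ agree up to sign. So
$\sum'\|G_{ij}\|^2\leq4u$, where $u=\min(v,w)$. Writing
$\Sigma=\sum'\|Y_{ij}\|^2$, we obtain
\begin{equation}
\label{equation:sum} J(V)={\sum}'\log\det(1+Y_{ij}Y_{ij}^*)
-2\,{\sum}'\tr G_{ij}+O(\sqrt{u\Sigma}+u).
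\end{equation}
Since $\iota_i+\iota_{-i}=\iota_i(1-a_i)$, and $\iota_i^*\iota_j=0$ for
$|i|\neq|j|$, the middle sum can be written in two ways:
\begin{equation}
\label{equation:trace}
\begin{aligned}
{\sum}'\tr G_{ij}&=\|P\delta\|^2-\sum_{i>0}\|P\iota_i(1-a_i)\|^2\\
&=-\|(1-P)\delta\|^2+\sum_{i>0}\|(1-P)\iota_i(1-a_i)\|^2.
\end{aligned}
\end{equation}

We prove \eqref{equation:large}. The second line of
\eqref{equation:trace} is at most $4w$. As
$0\leq Y_{ij}Y_{ij}^*\leq1$, the first sum in \eqref{equation:sum} is
at least $\Sigma\log2$. Since $\log 2>\frac12$, it follows that
$J(V)\geq\frac12\Sigma-O(w)$. Finally
$\|Y_{ij}\|^2=\tr((1-G_{ii})G_{jj})$. Summed over all pairs this is
$4n^2\tr(\bar G-\bar G^2)$, and the pairs with $|i|=|j|$ contribute at
most $4w$.

Now suppose $V\supset B$. The first line of \eqref{equation:trace} is
$2n\tr(1-m)+O(v)$, and $\Sigma\leq4nv$. Since
$Y_{ij}Y_{ij}^*=q-q^{1/2}pq^{1/2}$, we have
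$$0\leq\log\det(1+q)-\log\det(1+Y_{ij}Y_{ij}^*)\leq\tr p\,\tr q,$$
and these errors sum to at most $4v^2$. Inserting this in
\eqref{equation:sum} gives \eqref{equation:small}.
\end{proof}

Applied to $V=B$, the lemma shows that the walk moves away from tuples
which nearly fix a vector. Define
$$\psi_U(a)=-\log\det(1-m)-\tr m\in[0,\infty].$$
This function is continuous, and it is finite exactly when
$a_1,\ldots,a_n$ have no common nonzero fixed vector in $U$.

\begin{lemma}
\label{lemma:drift} If $\psi_U(a)<\infty$, then
$\psi_U(\phi_{ij}a)-\psi_U(a)=O(1)$ and
$${\sum}'\big(\psi_U(\phi_{ij}a)-\psi_U(a)\big)\leq
-\tfrac49\,n\|m\|^2+O(\sqrt n).$$
Consequently $\int\|m\|^2\,d\nu=O(n^{-1/2})$ for every
$\mu_n$-stationary $\nu$ for which $\psi_U$ is finite almost
everywhere.
\end{lemma}

\begin{proof}
The move $\phi_{ij}$ changes $\log\det(1-m)$ by $2\log\Jac(T_{ij}|B)$,
and changes $\tr m$ by $\frac1n(\tr(a_j\inv a_i)-\tr a_i)$. Both
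changes are $O(1)$. Summed over all moves, the first is $J(B)$ and the
second is $4n(\|m\|^2-\tr m)+O(1)$. Take $V=B$, so $v=d$, in
\eqref{equation:small}, and use
$\log\det(1+G)\geq\tr G-\frac12\tr G^2$. This gives
$$J(B)\geq4n\tr m-2n\sum_{i>0}\tr G_{ii}^2-O(\sqrt n).$$
So the sum in the lemma is at most
$-4n\|m\|^2+2n\sum_{i>0}\tr G_{ii}^2+O(\sqrt n)$.

Here $G_{ii}=(1-a_i)(\delta^*\delta)\inv(1-a_i)^*$. Let $\Pi$ be the
spectral projection of $m$ for the eigenvalues greater than $\frac34$.
Write $G_{ii}=G_i'+G_i''$, where
$G_i'=(1-a_i)\Pi(\delta^*\delta)\inv(1-a_i)^*$. Then $G_i'\geq0$ and
$0\leq G_i''\leq8/n$, so
$\tr G_{ii}^2\leq\tr G_i'+\frac8n\tr G_{ii}$. Summing,
$$\sum_{i>0}\tr G_{ii}^2\leq\tr\Pi+\frac{8d}n\leq
\frac{16}9\|m\|^2+\frac{8d}n.$$
This proves the inequality. The last statement follows by integrating
it and using Lemma \ref{lemma:additive}(1).
\end{proof}

\begin{lemma}
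\label{lemma:nocontraction} Let $U$ be irreducible over $\Ra$, and let
$n$ be large in terms of $d$. If $\nu$ is an ergodic
$\mu_n$-stationary measure carried by dense tuples, then $\chi(V)\geq0$
for every invariant field $V\subset U^n$.
\end{lemma}

\begin{proof}
If $U$ is trivial then $B=0$. Otherwise $\delta\inv$ maps $B$
equivariantly to the product bundle $U$, on which the moves act by the
identity. In both cases Lemma \ref{lemma:additive}(2) shows that $\chi$
vanishes on every invariant subfield of $B$. Applying that lemma to
$U^n\to U^n/B$ gives $\chi(V)=\chi(V+B)$. So we may assume
$V\supset B$ and $V\neq B$. By ergodicity $v$ and $w$ are constant. We
must show that $\int J(V)\,d\nu\geq0$.

Let $U'$ be the space of traceless symmetric operators on $U$, and let
$m'$ be the operator $m$ for $U'$. By irreducibility $U'$ has no
nonzero invariant vector. So by Lemma \ref{lemma:drift}, for large $n$
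the set $\Omega$ where $\|m'\|\leq\frac12$ has measure at least
$\frac12$. Put $\eta=\tr(\bar G-\bar G^2)\geq0$, and let
$G_0=\bar G-\frac v{nd}$ be the traceless part of $\bar G$. Then
$$\eta=\frac{vw}{n^2d}-\|G_0\|^2,\qquad
\frac1{2n}\sum_i\|G_{ii}-\bar G\|^2\leq\eta,$$
the second because $G_{ii}^2\leq G_{ii}$. On $\Omega$, using
$G_{-i,-i}=a_i\inv G_{ii}a_i$,
$$\|G_0\|^2\leq2\langle(1-m')G_0,G_0\rangle
=\frac1n\sum_{i>0}\|a_i\inv\bar Ga_i-\bar G\|^2
\leq\frac2n\sum_i\|G_{ii}-\bar G\|^2\leq4\eta.$$
Thus $\eta\geq vw/(5n^2d)$ on $\Omega$, and \eqref{equation:large}
gives
$$\int J(V)\,d\nu\geq w\Big(\frac v{5d}-O(1)\Big).$$
This is nonnegative if $v\geq v_0$, for some $v_0$ depending only on
$d$.

Suppose $v<v_0$, and let $G^B_{ii}$ denote the blocks for $B$. Since
$0\leq G_{ii}^B\leq G_{ii}\leq1$, we have
$$\log\det(1+G_{ii})-\log\det(1+G^B_{ii})\geq
\tfrac12\tr(G_{ii}-G_{ii}^B).$$
Subtracting \eqref{equation:small} for $B$ from \eqref{equation:small}
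for $V$, we get
$$J(V)-J(B)\geq2(n-1)(v-\dim B)-O(\sqrt n),$$
which is positive for large $n$. As $\int J(B)\,d\nu=0$, we are done.
\end{proof}

The last two lemmas are variants of known arguments; compare
\cite{Ge,CDM2}.

\begin{lemma}
\label{lemma:detect} Let $K$ be connected. There is an orthogonal
representation $U_0$ with no nonzero invariant vector, of dimension
bounded in terms of $\dim K$, such that any closed subgroup which fixes
no nonzero vector in $U_0$ and surjects onto the torus $K/[K,K]$ is all
of $K$.
\end{lemma}

\begin{proof}
Let $\bar K$ be the quotient of $K$ by its center. It is semisimple or
trivial, and there are finitely many possibilities for it in each
dimension. The closed subgroups of $\bar K$ form a compact space in the
Hausdorff metric. The point $\bar K$ is isolated, since some nonempty
open set of pairs consists of dense pairs \cite{Ku}. Every subgroup
close enough to a given subgroup $L$ is conjugate into $L$ \cite{MZ}.
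Hence there are finitely many proper closed subgroups such that every
proper closed subgroup is conjugate into one of them. By the
Peter--Weyl theorem each of these fixes a nonzero vector in some
nontrivial irreducible representation. Let $U_0$ be the sum of these
representations.

A closed subgroup with no fixed vector in $U_0$ surjects onto $\bar K$.
The commutator of its Lie algebra is then the Lie algebra of $[K,K]$,
so it contains $[K,K]$. The lemma follows.
\end{proof}

\begin{lemma}
\label{lemma:haar} Let $K$ be connected and $n$ large in terms of
$\dim K$. Then Haar measure is the only probability measure on $K^n$
which is invariant under all moves and is carried by dense tuples.
\end{lemma}

\begin{proof}
Let $\nu$ be such a measure. By Lemma \ref{lemma:drift} for $U_0$, we
have $\|m\|<\frac12$ on a set of positive measure. For such a tuple and
$n\geq8$, no $n-2$ entries have a common nonzero fixed vector in
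$U_0$, since a unit vector $y$ fixed by them would satisfy
$\langle my,y\rangle\geq1-4/n$. In the torus $K/[K,K]$, the identity
component of a product of closed subgroups is the product of their
identity components. So at most $\dim K$ of the entries already
generate a dense subgroup of this torus. By Lemma \ref{lemma:detect},
we can delete two entries and keep a dense tuple. After renumbering,
the set $\Omega_1$ where $(a_1,\ldots,a_{n-2})$ is dense has positive
measure.

The moves allow us to multiply $a_{n-1}$ and $a_n$ independently by
words in the other entries. So on $\Omega_1$ the conditional law of
$(a_{n-1},a_n)$ is invariant under a dense subgroup of $K^2$, and is
Haar measure. In the same way, on the set $\Omega_2$ where
$(a_{n-1},a_n)$ is dense, the conditional law of
$(a_1,\ldots,a_{n-2})$ is Haar measure. Haar-almost every pair in $K$
is dense (see \cite{Ge}), so $\Omega_1=\Omega_2$ up to a $\nu$-null
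set. Therefore the restriction of $\nu$ to $\Omega_1$ is a positive
multiple of Haar measure.

Subtract from $\nu$ the largest multiple of Haar measure that it
dominates. If the remainder were nonzero, the same argument would apply
to it after normalization and contradict maximality.
\end{proof}

We can now prove the remaining results.

\begin{proof}[Proof of Theorem \ref{theorem:stiff}]
We may assume that $\nu$ is ergodic. The closure of the group generated
by $a$ depends measurably on $a$ and is unchanged by moves, so it is
almost surely equal to one subgroup $L$. Replacing $K$ by $L$, which
does not increase the dimension, we may assume that $\nu$ is carried by
dense tuples. The tangent bundle of $K^n$ is an equivariant direct sum
of bundles $U^n$, where $U$ runs over the irreducible summands of the
adjoint representation. By Lemma \ref{lemma:additive}(2), applied to
the projections one at a time, $\chi$ of an invariant field is a sum of
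values of $\chi$ on invariant fields in these bundles. It is
nonnegative by Lemma \ref{lemma:nocontraction}. Theorem
\ref{theorem:general} gives $h(\nu)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:equidistribution} and
Corollary \ref{corollary:gap}]
Let $\mathcal U$ consist of $U_0$ and the nontrivial characters of $K$,
viewed as real representations. This family is countable, and its
dimensions are bounded in terms of $\dim K$. By Lemma
\ref{lemma:detect}, $a$ is dense exactly when $\psi_U(a)<\infty$ for
all $U\in\mathcal U$.

Let $\cM$ be the Markov operator of the walk, and fix
$U\in\mathcal U$. If $\psi_U(a)>\dim U$ then $\|m\|>\frac12$. So for
large $n$, Lemma \ref{lemma:drift} shows that $\psi_U$ has bounded
increments, whose mean is at most a negative constant wherever
$\dim U<\psi_U<\infty$. Hence for each small $\theta>0$ there are
$\varrho<1$ and $\beta<\infty$ such that $f=e^{\theta\psi_U}$ satisfies
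\begin{equation}
\label{equation:margulis} \cM f\leq\varrho f+\beta.
\end{equation}
In particular $\E f(a(k))$ is bounded, uniformly in $k$ and in $a$
ranging over a compact set of dense tuples.

Let $\nu$ be a limit of laws of $a(k)$, where $k\to\infty$ and $a$
varies in such a set. Then $\int f\,d\nu<\infty$ for each $U$, so $\nu$
is carried by dense tuples. The identity is a product of four moves. It
is also a product of five: perform in turn $a_2\mapsto a_3a_2$,
$a_1\mapsto a_2a_1$, $a_2\mapsto a_3\inv a_2$,
$a_1\mapsto a_3\inv a_1$ and $a_1\mapsto a_2\inv a_1$. So Foguel's
theorem shows that $\nu$ is stationary. It is invariant by Theorem
\ref{theorem:stiff}, and it is Haar measure by Lemma \ref{lemma:haar}.
This proves (1).

For (2), take $\theta$ so small that \eqref{equation:margulis} holds
for $2\theta$ as well. The martingale differences
$f(a(k+1))-\cM f(a(k))$ are then bounded in $L^2$, so their averages
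tend to zero almost surely. With \eqref{equation:margulis} this gives,
almost surely,
$$\limsup_{N\to\infty}\frac1N\sum_{k=1}^Nf(a(k))\leq
\frac\beta{1-\varrho}.$$
So almost surely every limit of the empirical measures is carried by
dense tuples. It is stationary by Breiman's theorem, and hence is Haar
measure as before.

Finally, $\gap$ is an infimum of continuous functions, so the set where
$\gap\geq\varepsilon$ is closed. Under the hypothesis of Corollary
\ref{corollary:gap}, part (1) shows that this set has positive Haar
measure. Fisher's zero-one law \cite{Fi} completes the proof.
\end{proof}

\section{Speculation and questions} \label{section:speculation}

Theorem \ref{theorem:general} applies to every $n$ and to every
finitely supported measure on $\Aut(F_n)$. The proof that no invariant
field is contracted, by contrast, uses both the size of $n$ and the
symmetry of $\mu_n$. We expect that neither is needed, and that the
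convergence is fast.

\begin{conjecture}
\label{conjecture:rate} Let $K$ be a compact connected semisimple Lie
group and $n\geq3$. Let $\mu$ be a finitely supported probability
measure on $\Aut(F_n)$ whose support contains the identity and
generates $\Aut(F_n)$ as a semigroup. Then for every dense $a$, the
measures $\mu^{*k}*\delta_a$ converge to Haar measure exponentially
fast on Lipschitz functions.
\end{conjecture}

\noindent For $n\geq6$ and almost every $a$, such a rate follows from
ergodicity and property $(T)$ for $\Aut(F_n)$ \cite{KKN}. A rate for
every $a$ seems to require a bound on the probability that two
independent walks come exponentially close. This resembles the
Diophantine estimate that is missing from the spectral gap conjecture,
and entropy arguments of the kind used here do not appear to supply it.

It would also be interesting to know whether the hypothesis of
Corollary \ref{corollary:gap} can be verified for an arithmetic
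subgroup of $SU(2)$. Every generating set of such a group has a gap by
\cite{BG}. What is needed is a lower bound that does not deteriorate
along the walk.

\end{document}
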